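\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Rb}{\overline{\mathbb R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{Index}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Multiple Characteristics, Landau Levels and Index Theory}
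\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the index problem for systems on a closed manifold that have a non-negative scalar principal symbol and are Fredholm with loss of one derivative. The characteristic set may be any closed set, and there is no filtration, bracket condition or constant rank condition. When this set is nowhere dense, the index is a sum of Toeplitz indices, one for each Landau level, on the part of it that is a nondegenerate symplectic submanifold. For real symbols that change sign we obtain the same formula with an additional Atiyah--Singer term, under a condition that is necessary for the Fredholm property unless closed bicharacteristics are too abundant. The proof is by reduction to the Atiyah--Singer theorem and does not use a parametrix.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

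\section{Introduction}

The standard example of a hypoelliptic operator with non-zero index is a sublaplacian on a contact manifold, perturbed by a multiple of the Reeb field. It belongs to a much larger class, for which hypoellipticity has been understood since the work of Melin and H\"ormander \cite{Me71,Ho75}: operators with a non-negative principal symbol that lose one derivative. The characteristic set of such an operator can be arbitrarily singular. In this paper we compute the index for this entire class, and then for real symbols of variable sign.

\subsection{Operators with real principal symbol}
Let $X$ be a closed Riemannian manifold of dimension $n$. Let $P$ be a classical pseudodifferential operator of order $m$ on $\CC^r$-valued half-densities, with principal symbol $p\,I_r$, where $p$ is a real function. We consider
\begin{equation}\label{map}
P\colon\{u\in H^{s+m-1}\mid Pu\in H^s\}\to H^s .
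\end{equation}
Replacing $P$ by $(1+\Delta)^{s/2}P(1+\Delta)^{(1-m-s)/2}$ reduces us to $m=1$, $s=0$. The principal and subprincipal symbols become
\begin{equation}\label{ab}
a=|\xi|^{1-m}p,\qquad b=|\xi|^{1-m}\Big(p_{\mathrm{sub}}+i\big(s+\tfrac{m-1}2\big)H_p\log|\xi|\Big).
\end{equation}
Here $H_pf=\{p,f\}=\partial_\xi p\,\partial_xf-\partial_xp\,\partial_\xi f$. We regard $a$ and the matrix $b$ as functions on the contact manifold $M=S^*X$, with contact form $\alpha=\xi\,dx$. The field $H_a$ induces a flow $\phi_t$ on $M$. The characteristic set is $\Sigma=\{a=0\}\subset M$. Every closed subset of $M$ arises in this way, even with $a\ge 0$.

Let $N$ be a manifold with contact form $\alpha$, oriented by $\alpha(d\alpha)^k$. We write $\Td(N)$ for the Todd class of $\ker\alpha$ with a complex structure compatible with $d\alpha$. For $u\colon N\to GL(r,\CC)$ equal to $1$ outside a compact set, put
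\[
\Ch(u)=-\sum_{l\ge0}\frac{l!}{(2l+1)!\,(2\pi i)^{l+1}}\tr(u^{-1}du)^{2l+1}.
\]
Continuous maps are first smoothed, and an automorphism of a vector bundle is first extended by the identity on a complementary bundle. In this notation the Atiyah--Singer theorem \cite{AS68} for an operator of order zero with invertible symbol $\sigma$ reads
\begin{equation}\label{AS}
\ind\Op(\sigma)=\int_M\Ch(\sigma)\wedge\Td(M).
\end{equation}

\subsection{Earlier index formulas}
Boutet de Monvel \cite{Bo79} proved the analog of \eqref{AS} for Toeplitz operators on a closed symplectic cone. Hypoelliptic operators with such a cone as characteristic set are closely tied to Toeplitz operators \cite{Bo74}. H\"ormander \cite{Ho71} treated hypoelliptic operators with slowly varying symbols, a condition that excludes the operators with a Toeplitz term below.

On contact manifolds, the index problem in the Heisenberg calculus was studied by Epstein and Melrose \cite{EM} and solved in $K$-theory by van Erp \cite{vE10} and Baum and van Erp \cite{BvE14}. Gorokhovsky and van Erp \cite{GvE22} found a local formula. Goffeng and Kuzmin \cite{GK22} obtained explicit formulas on regular filtered manifolds with flat coadjoint orbits, and Goffeng and Helffer \cite{GH24} studied sublaplacians of higher step. The most general result in this direction is the theorem of Mohsen \cite{Mo22}, based on \cite{AMY22}. It expresses the index of a $*$-maximally hypoelliptic differential operator through the inverse of a Connes--Thom isomorphism.

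The results of the last paragraph start from a filtration of the vector fields on $X$, which determines a calculus. A general non-negative symbol provides no such structure. It need not be a sum of squares of smooth functions, and it may vanish to infinite order.

\subsection{The formula for non-negative symbols}
Let $M_\pm$ be the closure of $\{\pm a>0\}$. The characteristic set is the disjoint union of
\[
\Sigma_h=M_+\cap M_-,\qquad \Sigma_\pm=(\Sigma\cap M_\pm)\setminus\Sigma_h,\qquad \Sigma_0=M\setminus(M_+\cup M_-).
\]
The set $\Sigma_0$ is the interior of $\Sigma$. Near $\rho\in\Sigma_\pm$ we have $\pm a\ge0$. In suitable linear symplectic coordinates on $T_\rho(T^*X)$, the quadratic Taylor polynomial of $\pm a$ is
\begin{equation}\label{Q}
Q_\rho=\sum_{l=1}^{d}\mu_l(y_l^2+\eta_l^2)+\sum_{l=d+1}^{d+d'}y_l^2,\qquad \mu_l>0
\end{equation}
(see \cite[Section 21.5]{Ho85}). The function $e(\rho)=\sum\mu_l$ is continuous on $\Sigma_\pm$.

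Let $N_\pm\subset\Sigma_\pm$ be the set of points near which the cone over $\Sigma$ is a symplectic submanifold whose tangent spaces are the kernels of $Q$. There $d\ge1$ and $d'=0$. The set $N=N_+\cup N_-$ is open in $\Sigma$ and is a contact submanifold of $M$. It is not closed in general, and its components may have different dimensions. Define
\[
Z_\rho=\begin{cases}
\{\pm\sum_l(2k_l+1)\mu_l\mid k_l=0,1,2,\dots\}&\rho\in N_\pm,\\
\pm[e(\rho),\infty)&\rho\in\Sigma_\pm\setminus N,\\
\{0\}&\rho\in\Sigma_0.
\end{cases}
\]
Our first condition is
\begin{equation}\tag{I}
\lambda+b(\rho)\text{ is invertible for all }\rho\in\Sigma\setminus\Sigma_h,\ \lambda\in Z_\rho .
\end{equation}
For scalar operators with $a\ge0$, conditions of this form for hypoellipticity with loss of one derivative go back to \cite{Ho75}.

The symplectic normal bundle $\nu$ of $N$ has a unique compatible complex structure that preserves $Q$. The functions $\eta_l+iy_l$ form a basis of the complex dual $\nu^*$. Let $\mu$ be the endomorphism of $\nu^*$ that multiplies them by $\mu_l$. We let it act on symmetric and exterior powers as a derivation. The $j$-th \emph{Landau level} is the bundle $\Sym^j\nu^*$ with the endomorphism
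\[
h_j=e+2\mu .
\]
Its eigenvalues are $\sum(2k_l+1)\mu_l$ with $\sum k_l=j$. Let
\begin{equation}\label{C}
C=\{\rho\in N_\pm\mid \pm b(\rho)\text{ has an eigenvalue in }(-\infty,-e(\rho)]\}.
\end{equation}
Under the hypotheses of our theorems $C$ is compact (Lemma \ref{choices}). Choose $\kappa\in C_c(N)$ with $0\le\kappa\le1$ and $\kappa=1$ on $C$, and choose $L>\|b\|_\infty$. On $N_\pm$ put
\begin{equation}\label{uj}
u_j=\big(h_j\pm b+(1-\kappa)L\big)\big(h_j\pm b+L\big)^{-1}.
\end{equation}
By (I) this is an automorphism of $\Sym^j\nu^*\otimes\CC^r$, equal to $1$ outside a compact set. Its homotopy class does not depend on $\kappa$ or $L$, and is trivial for large $j$.

\begin{theorem}\label{thm1}
Suppose that $p\ge0$ and that $\Sigma$ has empty interior. Then \eqref{map} is Fredholm if and only if \emph{(I)} holds. In that case, for every $s$,
\[
\ind P=\sum_{j\ge0}\int_N\Ch(u_j)\wedge\Td(N).
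\]
\end{theorem}

Thus the singular, degenerate and non-symplectic parts of $\Sigma$ restrict the subprincipal symbol, but they contribute nothing to the index. If $N$ is empty, the index is zero.

\subsection{The general formula}
On $\Sigma_h$ the flow need not be stationary, and we use the transport equation
\begin{equation}\label{transport}
v'(t)=-i\,b(\phi_t\rho)\,v(t).
\end{equation}
Our second condition is that \eqref{transport} has an exponential dichotomy:
\begin{itemize}
\item[(II)] There is a continuous splitting $\Sigma_h\times\CC^r=E^+\oplus E^-$, invariant under \eqref{transport}, and there are $c,\delta>0$ such that $|v(t)|\le ce^{-\delta|t|}|v(0)|$ for $v(0)\in E^\pm_\rho$ and $\pm t\le0$.
\end{itemize}
We call $b$ \emph{admissible} if (I) and (II) hold. Let $\Gamma=\pm1$ on $E^\pm$, and extend $\Gamma$ to a continuous matrix function on $M$ with support close to $\Sigma_h$. Let $\chi_\pm$ be cutoff functions that equal $1$ on $M_\pm$ and have support close to $M_\pm$. For large $K$ and $L$,
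\begin{equation}\label{sigma}
\sigma=b+iK\Gamma+L(\chi_+-\chi_-)
\end{equation}
is invertible on all of $M$. These choices are made precise in Section \ref{sec:choices}.

Let $\Sigma_\reg=\{a=0,\ da\ne0\}$. We call $a$ \emph{non-resonant} if the points $\rho$ for which $t\mapsto\phi_t\rho$ is injective are dense in $\Sigma_\reg$. This holds vacuously if $a\ge0$.

\begin{theorem}\label{thm2}
Let $p$ be any real principal symbol. If $b$ is admissible, then \eqref{map} is Fredholm and
\[
\ind P=\int_M\Ch(\sigma)\wedge\Td(M)+\sum_{j\ge0}\int_N\Ch(u_j)\wedge\Td(N).
\]
Conversely, if \eqref{map} is Fredholm then \emph{(I)} holds, and if $a$ is non-resonant then \emph{(II)} holds as well.
\end{theorem}

For $p=0$ this is \eqref{AS}. Theorem \ref{thm1} is also a special case. There $\sigma=b+L$ is homotopic to $1$, and $b|_\Sigma$ does not depend on $s$ because $dp=0$ on $\Sigma$. An operator on a non-trivial bundle is brought into our setting by adding an invertible operator $A'+i$ on a complementary bundle, with $A'$ selfadjoint and with principal symbol $a$.

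The use of transport equations in Fredholm criteria is familiar from operators with shifts \cite{AL94,SSS16}, advective equations \cite{Sh06} and non-elliptic Fredholm theory \cite{Va13}. The contribution of this paper is the treatment of multiple characteristics, with no assumption on their structure.

The theorem has two limits. First, non-resonance cannot be dropped from the converse. The operator $-i\partial_\theta+\frac12$ on $S^1\times S^1$ is invertible and violates (II), and our formula does not cover such operators. Second, the principal symbol is scalar. On a contact manifold we therefore recover the index of the second order operators of \cite{vE10,BvE14}, but not the whole theorem of \cite{GvE22}.

\subsection{Outline of the proof}
In Section \ref{sec:alg} we describe the algebra generated, modulo compact operators, by the operators of order zero and the resolvent of the principal part of $P$. Away from $\Sigma_h$ it is commutative. In Section \ref{sec:spec} we show that its spectrum over a point of $\Sigma_\pm\setminus N$ is a closed half-line. A half-line has no $K$-theory, which is why only $N$ appears in the formula. In Section \ref{sec:landau} we compute the index over $N$ by a microlocal version of the Bott--Dirac operator (compare \cite[Section 19.2]{Ho85}). The Fredholm criterion is proved in Section \ref{sec:fred}, and the index formula in Section \ref{sec:proof}. Section \ref{sec:ex} contains examples.

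\section{The symbol algebra}\label{sec:alg}

\subsection{Functions of a first order operator}
Fix a formally selfadjoint scalar operator $A$ with principal symbol $a$ and subprincipal symbol $0$. By Friedrichs' lemma, a symmetric operator of order at most one on $X$ is essentially selfadjoint. The domain of $A$ is $\{u\in L^2\mid Au\in L^2\}$. Up to a compact operator, $P$ equals
\[
P_b=A+\Op(b).
\]
From now on $b$ is allowed to be merely continuous, with $\Op(b)$ in the norm closure of the operators of order zero.

Let $\cQ$ be the Calkin algebra of $L^2(X)$. We identify $f\in C(M)$ with the class of $\Op(f)$ in $\cQ$, and use the same letter for a bounded operator and its class. Put $\Rb=[-\infty,\infty]$.

\begin{lemma}\label{inter}
Let $S,S'$ be selfadjoint operators. Let $F$ be a bounded operator that maps a core of $S$ into the domain of $S'$, such that $R=S'F-FS$ is bounded. Then
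\[
\|\arctan(S')F-F\arctan(S)\|\le\|R\|.
\]
If $(S'+i)^{-1}R(S+i)^{-1}$ is compact, then $g(S')F-Fg(S)$ is compact for all $g\in C(\Rb)$.
\end{lemma}

\begin{proof}
We have $2\arctan x=\sum_\pm\int_1^\infty(x\pm it)^{-1}dt$, with the two signs added under the integral. Hence
\[
\arctan(S')F-F\arctan(S)=-\frac12\sum_\pm\int_1^\infty(S'\pm it)^{-1}R(S\pm it)^{-1}dt .
\]
This converges in norm and gives the estimate. It also gives the second claim for $g=\arctan$. The functions $g$ for which that claim holds form a closed unital algebra, and $\arctan$ generates $C(\Rb)$.
\end{proof}

\begin{lemma}\label{local}
\begin{itemize}
\item[(a)] If $f|_\Sigma=0$ and $g\in C_0(\RR)$, then $fg(A)=g(A)f=0$ in $\cQ$.
\item[(b)] Let $V\subset M$ be open, with $da=0$ on $\Sigma\cap V$. Let $A'$ be a selfadjoint first order operator with subprincipal symbol $0$ and principal symbol equal to $a$ on $V$. Then $g(A')f=fg(A)$ for $f\in C_0(V)$, $g\in C(\Rb)$. In particular $g(A)$ commutes with $C_0(V)$.
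\item[(c)] Let $f\in C_0(V)$ and $g\in C(\Rb)$. If $\pm a>0$ on $V$, then $fg(A)=g(\pm\infty)f$. If $a=0$ on $V$, then $fg(A)=g(0)f$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $f$ is smooth and supported off $\Sigma$. Then $\Op(f)=RA+R'$ with $R,R'$ of order $-1$, so $\Op(f)(A+i)^{-1}$ is compact.

(b) Take $F=\Op(f)$ with microsupport in $V$. Then $A'F-FA$ has order zero, and its symbol $-iH_af$ vanishes on $\Sigma$. Apply (a) and Lemma \ref{inter}.

(c) Apply (b) near the support of $f\in C_c(V)$, with $A'$ elliptic and semibounded, or with $A'=0$.
\end{proof}

\subsection{A crossed product}
We use standard facts on crossed products, for which see \cite{Wi07}. By Egorov's theorem, $e^{itA}\Op(f)e^{-itA}-\Op(f\circ\phi_t)$ is compact. So the group $e^{itA}$ and the norm closure $\overline{\Psi^0}$ of the operators of order zero give a representation of $\overline{\Psi^0}\rtimes\RR$. It maps $\cK\rtimes\RR$ into the compact operators $\cK$. We obtain a $*$-homomorphism
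\[
\pi\colon\cA=C(M)\rtimes\RR\to\cQ,\qquad \pi(fg(\ba))=fg(A),
\]
where $\ba$ is the generator of $\RR$ and $g\in C_0(\RR)$. By Lemma \ref{local}(a), $\pi$ factors through $C(\Sigma)\rtimes\RR$.

The operator $P_b$ is Fredholm if and only if $P_b(A+i)^{-1}$ is, and they have the same index. The class of $P_b(A+i)^{-1}$ in $M_r(\cQ)$ is the image under $\pi$ of
\[
x(b)=1+(b-i)(\ba+i)^{-1}.
\]

Let $\Sigma'=\Sigma\setminus\overline{\Sigma_\reg}$. This set is open in $\Sigma$, contains $\Sigma\setminus\Sigma_h$, and consists of critical points of $a$. The flow is stationary there, so $C(\Sigma)\rtimes\RR$ contains the ideal $C_0(\Sigma'\times\RR)$. The image of this ideal under $\pi$ is $C_0(\cZ)$ for a closed set
\[
\cZ\subset\Sigma'\times\RR .
\]
A point $(\rho,\lambda)$ lies outside $\cZ$ exactly when $fg(A)=0$ for some $f,g$ with $f(\rho)g(\lambda)\ne0$. We call the fiber $\cZ_\rho$ the \emph{local spectrum} at $\rho$. Each point of $\cZ$ extends to a character of $\pi(\cA)+\CC1$, and
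\begin{equation}\label{char}
x(b)(\rho,\lambda)=(\lambda+b(\rho))(\lambda+i)^{-1}.
\end{equation}

\section{The local spectrum}\label{sec:spec}

\begin{proposition}\label{spectrum}
For $\rho\in\Sigma\setminus\Sigma_h$ we have $\cZ_\rho=Z_\rho$. For $\rho\in\Sigma'\cap\Sigma_h$ we have $\cZ_\rho=\RR$.
\end{proposition}

In this section we prove all of this except the inclusion $\cZ_\rho\subset Z_\rho$ on $N$, which is Lemma \ref{ladder}. The case $\rho\in\Sigma_0$ follows from Lemma \ref{local}(c). Replacing $A$ by $-A$ exchanges $\Sigma_+$ and $\Sigma_-$, so of these two we only treat $\Sigma_+$.

\subsection{The lower bound}
We use Melin's inequality \cite{Me71}, \cite[Theorem 22.3.3]{Ho85} in the following form. Let $A'$ be selfadjoint of order one, with principal symbol $a'\ge0$ and subprincipal symbol $0$. If $e\ge c$ on the zero set of $a'$, then for every $\varepsilon>0$
\[
(A'u,u)\ge(c-\varepsilon)\|u\|^2-C_\varepsilon\|u\|_{-1/2}^2 .
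\]
In particular $A'$ is bounded below and has no essential spectrum below $c$.

\begin{lemma}\label{melin}
Let $\rho\in\Sigma_+$ and $\varepsilon>0$. There is a neighborhood $V$ of $\rho$ such that $fg(A)=0$ for all $f\in C_0(V)$ and all $g\in C(\Rb)$ that vanish on $[e(\rho)-\varepsilon,\infty]$. Hence $\cZ_\rho\subset[e(\rho),\infty)$.
\end{lemma}

\begin{proof}
Take $a'=\chi a+(1-\chi)|\xi|$, where $0\le\chi\le1$, the set $\{\chi=1\}$ is a closed ball around $\rho$, and $\chi$ has small support. Then $a'\ge0$. At a zero of $a'$ the functions $a$ and $a'$ have the same Hessian, so $e\ge e(\rho)-\varepsilon$ there. By Melin's inequality $g(A')$ is compact. Now apply Lemma \ref{local}(b).
\end{proof}

\subsection{Quasimodes}
The Weyl quantization $Q_\rho^w$ of \eqref{Q} has spectrum $\{\sum(2k_l+1)\mu_l\}$ if $d'=0$, and $[e(\rho),\infty)$ if $d'>0$.

\begin{lemma}\label{quasi}
Let $\rho\in\Sigma_+$. Suppose that $\rho_k\to\rho$ in $M$ and $R_k\to\infty$, with
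\[
R_k\,a(\rho_k)\to c,\qquad R_k\,|da(\rho_k)|^2\to0 .
\]
Then $\cZ_\rho$ contains the spectrum of $c+Q^w_\rho$.
\end{lemma}

\begin{proof}
In local coordinates $A=a^w(x,D)$ modulo order $-1$. Write $\rho_k=(x_k,\xi_k)$, and for $\psi\in C_c^\infty(\RR^n)$ put
\[
(U_k\psi)(x)=R_k^{n/4}e^{iR_kx\cdot\xi_k}\psi\big(R_k^{1/2}(x-x_k)\big).
\]
Then $U_k\psi\to0$ weakly. Conjugation by $U_k$ turns $a^w(x,D)$ into the Weyl operator with symbol
\[
R_k\,a(x_k+R_k^{-1/2}y,\ \xi_k+R_k^{-1/2}\eta).
\]
By Taylor's formula this converges to $c+Q_\rho(y,\eta)$. In the region $|\eta|\le R_k^{1/2}|\xi_k|/2$ the error and its derivatives are $o(1)$ times a polynomial. The other region is negligible, because $\hat\psi$ decays rapidly. Therefore
\[
\|AU_k\psi-U_k(c+Q_\rho^w)\psi\|\to0,\qquad\|(\Op(f)-f(\rho))U_k\psi\|\to0 .
\]
Let $\lambda$ be in the spectrum of $c+Q^w_\rho$, and take approximate eigenfunctions for $\psi$. A diagonal sequence shows that the norm of $fg(A)$ in $\cQ$ is at least $|f(\rho)g(\lambda)|$.
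\end{proof}

Taking $\rho_k=\rho$ gives $Z_\rho\subset\cZ_\rho$ if $\rho\in N_+$ or if $d'>0$. It remains to consider $\rho\in\Sigma_+\setminus N$ with $d'=0$. Then $\ker Q_\rho$ is symplectic. By the Morse lemma with parameters, there are coordinates $(w,z)$ on $M$ centered at $\rho$ in which
\[
a=|w|^2+g(z),
\]
where $g\ge0$ and the Hessian of $g$ vanishes at $0$. If $g$ vanished near $0$, then $\rho$ would lie in $N$ or in $\Sigma_0$. So there are $z_k\to0$ with $g(z_k)>0$.

Let $\varepsilon>0$. Near $0$ the Hessian of $g$ has norm at most $\varepsilon$, so for large $k$
\[
0\le g\big(z_k-\varepsilon^{-1}\nabla g(z_k)\big)\le g(z_k)-\frac{|\nabla g(z_k)|^2}{2\varepsilon}.
\]
Hence $|\nabla g(z_k)|^2/g(z_k)\to0$. For any $c>0$, Lemma \ref{quasi} applies with $\rho_k=(0,z_k)$ and $R_k=c/g(z_k)$. It gives $e(\rho)+c\in\cZ_\rho$. Together with Lemma \ref{melin}, this proves $\cZ_\rho=[e(\rho),\infty)$ for all $\rho\in\Sigma_+\setminus N$.

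\subsection{Points where the sign changes}
At a degenerate change of sign we replace quasimodes by an index argument.

\begin{lemma}\label{nogap}
Let $V\subset M$ be a connected open set on which $a$ takes both signs. Suppose that $g(A)$ commutes with $C_0(V)$ for all $g\in C(\Rb)$. Then there is no non-empty open interval $J$ such that $fg(A)=0$ for all $f\in C_0(V)$ and $g\in C_0(J)$.
\end{lemma}

\begin{proof}
Suppose that $J$ exists. We may take it bounded. Let $g$ be continuous, equal to $0$ on the left of $J$ and to $1$ on the right. Then $f\mapsto fg(A)$ is a $*$-homomorphism $C_0(V)\to\cQ$, so it defines an index map on $K_1(C_0(V))$.

Take small balls in $V\cap\{a>0\}$ and in $V\cap\{a<0\}$. Their Bott generators have the same image in $K_1(C_0(V))$, because $V$ is connected. By Lemma \ref{local}(c) and \eqref{AS}, the first has index $\pm1$ and the second has index $0$. This is a contradiction.
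\end{proof}

Let $\rho\in\Sigma'\cap\Sigma_h$. On every small ball $V$ around $\rho$, the hypotheses of Lemma \ref{nogap} hold by Lemma \ref{local}(b). Since $\cZ$ is closed, $\cZ_\rho=\RR$.

\section{Landau levels}\label{sec:landau}

Let $\cZ_N$ be the part of $\cZ$ over $N$. An invertible element $y\in1+M_r(C_0(\cZ_N))$ lies in $M_r(\cQ)$, so it has a Fredholm index. The aim of this section is the following formula.

\begin{proposition}\label{toeplitz}
Suppose that $y=1$ outside the part of $\cZ_N$ over a compact subset of $N$. Then
\[
\ind y=\sum_{j\ge0}\int_N\Ch\big(y(\cdot,\pm h_j)\big)\wedge\Td(N),
\]
where the sign is $\pm$ on $N_\pm$.
\end{proposition}

We may work on one component of $N_+$. Fix a compact subset $N_0$ of it, outside of which $y=1$.

Let $\cD$ be the algebra of square matrices over $\cQ$, of a suitable size, that commute with $C(M)$. Let $\cD_\rho$ be its quotient by the closed ideal generated by the functions that vanish at $\rho$. We say that a statement holds \emph{at} $\rho$ if it holds in $\cD_\rho$. An element of $\cD$ is zero, or invertible, if and only if it is so at every point \cite[Theorem 7.47]{Do72}. For a matrix over $C_0(\cZ)$, passing to $\cD_\rho$ amounts to restriction to $\cZ_\rho$.

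\subsection{The Koszul operator}
By the Morse--Bott lemma, a relatively compact neighborhood of $N_0$ in $N$ has a tubular neighborhood $w\colon U\hookrightarrow\nu$ in $M$ on which $a=Q(w)$. We give $\nu$ the hermitian norm $|w|^2=Q(w)$.

Embed the pullback of $\Lambda\nu^*$ to $U$ isometrically in a trivial graded bundle, with grading operator $\gamma$. Let $q=q^\ev+q^\od$ be the projection onto it. If $\iota(w)$ denotes contraction with $w$, put
\[
c=|\xi|^{1/2}\big(\iota(w)+\iota(w)^*\big).
\]
Then $c=qcq$ is odd and hermitian, and $c^2=aq$.

At a point of $N$, the forms $\zeta_l=\mu_l^{1/2}(\eta_l+iy_l)$ are an orthonormal basis of $\nu^*$. To first order, $c=\sum(\zeta_l\iota_l+\bar\zeta_l\iota_l^*)$, where $\iota_l^*$ is exterior multiplication by $\zeta_l$. Since $\{\bar\zeta_l,\zeta_l\}=2i\mu_l$, we find on $N$
\begin{equation}\label{bracket}
\frac1{2i}\{c,c\}=\sum_l\mu_l(\iota_l^*\iota_l-\iota_l\iota_l^*)=2\mu-e\qquad\text{on }\Lambda\nu^* .
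\end{equation}

Choose a cutoff $\chi\in C_c^\infty(U)$ that equals $1$ on a neighborhood $U'$ of $N_0$. Let $D$ be an odd selfadjoint operator of order $\frac12$ with principal symbol $\chi c$. Below, $q$ stands for the globally defined function $\chi q$, and likewise for $q^\ev$ and $q^\od$.

\begin{lemma}\label{koszul}
For $g\in C(\Rb)$, the element $g(D)$ lies in $\cD$ and commutes with $q$. Let $\rho\in U'$.
\begin{itemize}
\item[(a)] If $\rho\in N$ and $g\in C_0(\RR)$, then at $\rho$ the element $qg(D^2)$ is the function $\lambda\mapsto g(\lambda-e+2\mu)$ on $\cZ_\rho$, with values in the endomorphisms of $\Lambda\nu_\rho^*$.
\item[(b)] If $\rho\notin N$, then at $\rho$ we have $qg(D)=g(\infty)q_++g(-\infty)q_-$, where $q_\pm=\frac12(q\pm c/|w|)$.
\end{itemize}
\end{lemma}

\begin{proof}
The commutators of $D$ with $\Op(q)$ and with scalar operators of order zero have order $-\frac12$. So the first claim follows from Lemma \ref{inter}.

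(a) Let $B$ be selfadjoint of order zero, with symbol equal to $(2\mu-e)q$ on $N\cap U'$. Let $F=\Op(fq)$ have microsupport in $U'$, where $f\in C_c^\infty(U')$. The operator $(A+B)F-FD^2$ has order zero. Its symbol vanishes on $\Sigma$, by \eqref{bracket} and because $a$ and $da$ vanish on $N$. By Lemmas \ref{inter} and \ref{local}(a), we have $g(A+B)F=Fg(D^2)$ in $\cQ$.

The resolvent $(A+B+i)^{-1}$ equals $(A+i)^{-1}\big(1+B(A+i)^{-1}\big)^{-1}$. So it is a matrix over $\pi(\cA)$, and its value at $(\rho,\lambda)\in\cZ$ on the range of $q$ is $(\lambda+2\mu-e+i)^{-1}$. This gives (a).

(b) Let $S$ be a positive elliptic scalar operator of order $\frac12$ with symbol $\sqrt a$ near $\rho$. For $f$ supported near $\rho$, the operator $D\Op(fq_\pm)\mp\Op(fq_\pm)S$ has order $-\frac12$. Apply Lemma \ref{inter}.
\end{proof}

\begin{lemma}\label{ladder}
For $\rho\in N_+$ we have $\cZ_\rho\subset Z_\rho$.
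\end{lemma}

\begin{proof}
Carry out the construction above with $\rho\in N_0$. Let $g\in C_0(\RR)$ vanish near $0$. Choose an odd function $G\in C(\Rb)$ with $G(x)^2=1$ whenever $g(x^2)\ne0$. At $\rho$ we have
\[
G(D)\,q^\ev g(D^2)\,G(D)=q^\od g(D^2).
\]
So if $q^\od g(D^2)$ is zero at $\rho$, then so is $q^\ev g(D^2)$, by the same identity with the parities exchanged.

Let $\lambda\in\cZ_\rho$ with $\lambda\ne e(\rho)$. By Lemma \ref{koszul}(a) in degree zero, $\lambda-e$ is a non-zero point of the spectrum of $D^2$ on the even part. Hence it is in the spectrum on the odd part. This means that
\[
\lambda-2\sum_{l\in I}\mu_l\in\cZ_\rho
\]
for some set $I$ with an odd number of elements. By Lemma \ref{melin} this descent stops after finitely many steps, and it can only stop at $e(\rho)$. So $\lambda\in Z_\rho$.
\end{proof}

This completes the proof of Proposition \ref{spectrum}. In particular, $y(\cdot,\pm h_j)$ is defined.

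\subsection{The lowest level}
For a bundle $V=\Sym^j\nu^*\otimes\Lambda^k\nu^*$, or a sum of such bundles, define
\[
y[V](\rho,\lambda)=y(\rho,\lambda+2\mu)\quad\text{on }V_\rho\otimes\CC^r .
\]
This is defined and invertible, because $Z_\rho$ is stable under addition of the eigenvalues of $2\mu$. We extend it by the identity on a complementary bundle.

\begin{lemma}\label{susy}
Let $u=y(\cdot,e)$. Then
\[
\ind y[\Lambda^\ev\nu^*]-\ind y[\Lambda^\od\nu^*]=\int_N\Ch(u)\wedge\Td(N).
\]
\end{lemma}

\begin{proof}
We pull $u$ back to $U$. It acts on the factor $\CC^r$, so it commutes with $q$, with $\gamma$ and with the functions of $D$.

\emph{Step 1: reduction to a projection.} By Lemma \ref{koszul}(a) and Proposition \ref{spectrum}, at points of $N\cap U'$ the spectrum of $D^2$ on the range of $q$ lies in $\{0\}\cup[\varepsilon,\infty)$, for a fixed $\varepsilon>0$. The value $0$ occurs only for $\lambda=e$ in degree zero. Let $G$ be odd and continuous, with $|G|\le1$ and $G(x)=\sgn x$ for $x^2\ge\varepsilon$. Put
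\[
F=G(D),\qquad\Pi=q(1-F^2).
\]
At every point of $U'$, $\Pi$ is a projection with $\Pi\le q^\ev$. It is zero off $N$.

Let $Y=y[\Lambda\nu^*]$. At points of $N_0$ it equals $y(\rho,e+D^2)$ on the range of $q$, and elsewhere it is $1$. So $Y$ commutes with $F$, and $(Y-1)F^2(1-F^2)=0$. Hence
\[
Y=\big(1+(Y-1)F^2\big)\big(1+(u-1)\Pi\big).
\]
Since $F$ is odd, the even and odd parts of the first factor have the form $1+ST$ and $1+TS$. These have the same index. So the left side of the lemma equals the index of $1+(u-1)\Pi$.

\emph{Step 2: deformation to a classical symbol.} Choose $\delta>0$ such that the tube $\{|w|\le2\delta\}$ over $N_0$ lies in $U'$. For $0\le t\le1$ put
\[
F_t=(1-t)\,\frac{\chi c}{\max(|w|,\delta)}+t\,qF,\qquad W_t=F_t+\gamma(1-F_t^2)^{1/2}.
\]
Then $F_t$ is an odd selfadjoint contraction in $\cD$, and $W_t$ is a selfadjoint unitary. At points of $U'$, the element
\[
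p_t=W_t\,q^\ev\,W_t
\]
is a projection. By Lemma \ref{koszul}(b), $p_t=q^\od$ at the points of $U'$ with $|w|\ge\delta$.

Let $\theta$ be a function of $|w|$ that equals $1$ for $|w|\le\delta$ and $0$ for $|w|\ge2\delta$. Define
\[
T_t=1+(p_t-q^\od)\,\theta(u-1)\big(1+q^\od\,\theta(u^{-1}-1)\big).
\]
At the points of the tube $\{|w|\le\delta\}$ over $N_0$,
\[
T_t=\big(1+p_t(u-1)\big)\big(1+q^\od(u^{-1}-1)\big).
\]
At all other points $T_t=1$. So $T_t$ is a norm continuous path of invertible elements. At points of $U'$ we have $p_1=q^\od+\Pi$, and therefore $T_1=1+(u-1)\Pi$.

\emph{Step 3: the index of $T_0$.} The element $T_0$ is a matrix function on $M$. It represents the product of $[u]$ with $[p_0]-[q^\od]$. The latter is the class of the Koszul complex $(\Lambda\nu^*,\iota(w))$. Its Chern character is $\Td(\nu)^{-1}$ times the Thom class of $\nu$ in cohomology.

Along $N$, the contact bundle of $M$ is the symplectic direct sum of the contact bundle of $N$ and $\nu$. So the orientations agree, and $\Td(M)|_N=\Td(N)\Td(\nu)$. By \eqref{AS},
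\[
\ind T_0=\int_N\Ch(u)\wedge\Td(N).\qedhere
\]
\end{proof}

\subsection{All levels}
\begin{proof}[Proof of Proposition \ref{toeplitz}]
Cutting off $y-1$ at large $\lambda$ is a small perturbation, and it changes neither side. So assume that $y-1$ has compact support. Then $y[\Sym^j\nu^*\otimes\Lambda^k\nu^*]=1$ when $j+k$ is large.

For $l>0$, the sum of the Koszul differential and the de Rham differential on
\[
\bigoplus_{j+k=l}\Sym^j\nu^*\otimes\Lambda^k\nu^*
\]
has square $l$ and commutes with $\mu$. It is therefore an isomorphism between the parts with $k$ even and $k$ odd, and it conjugates the corresponding elements $y[V]$. Only $l=0$ survives in the alternating sum, so
\[
\ind y=\sum_{j\ge0}\Big(\ind y[\Sym^j\nu^*\otimes\Lambda^\ev\nu^*]-\ind y[\Sym^j\nu^*\otimes\Lambda^\od\nu^*]\Big).
\]
Apply Lemma \ref{susy} to each $y[\Sym^j\nu^*]$. Its value at $\lambda=e$ is $y(\cdot,h_j)$.
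\end{proof}

\section{The Fredholm criterion}\label{sec:fred}

\subsection{Orbit representations}
For $\rho\in M$, let $\pi_\rho$ be the representation of $\cA$ on $L^2(\RR)$ in which $f$ acts by $f(\phi_t\rho)$ and $\ba$ acts by $D_t=-i\,d/dt$. Then
\[
\pi_\rho(x(b))=\ell_\rho(D_t+i)^{-1},\qquad\ell_\rho=D_t+b(\phi_t\rho).
\]
Since $\RR$ is amenable, the sum of the $\pi_\rho$ with $\rho\in\Sigma_h$ is faithful on $C(\Sigma_h)\rtimes\RR$. The next lemma is a standard characterization of dichotomies (see \cite{CL99}). We recall the proof.

\begin{lemma}\label{dich}
Condition \emph{(II)} holds if and only if the operators $\ell_\rho\colon H^1(\RR)\to L^2(\RR)$, $\rho\in\Sigma_h$, are invertible with uniformly bounded inverses. Equivalently, $x(b)$ is invertible over the unitalization of $C(\Sigma_h)\rtimes\RR$.
\end{lemma}

\begin{proof}
Under (II), propagating $E^-$ forward and $E^+$ backward gives a Green's function for $\ell_\rho$ that satisfies
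\begin{equation}\label{green}
|G_\rho(t,t')|\le c_0e^{-\delta|t-t'|}.
\end{equation}

Conversely, suppose that $\|\ell_\rho^{-1}\|\le c_1$ on $L^2$. Let $E_\rho^\pm$ be the space of initial values of solutions of \eqref{transport} that are square integrable near $\mp\infty$. Injectivity of $\ell_\rho$ gives $E^+_\rho\cap E^-_\rho=0$. Surjectivity gives a square integrable solution on $\RR\setminus\{0\}$ with any prescribed jump at $0$. So $E_\rho^+\oplus E_\rho^-=\CC^r$.

Let $v(0)\in E^-_\rho$. Apply the bound for $\ell_\rho^{-1}$ to $\chi(t)e^{\delta\min(t,T)}v(t)$, where $\delta=1/(2c_1)$ and $\chi$ rises from $0$ to $1$ on $[0,1]$. Letting $T\to\infty$ bounds $\int_0^\infty e^{2\delta t}|v|^2dt$ by a uniform multiple of $|v(0)|^2$. Since $b$ is bounded, $v$ decays exponentially with uniform constants. The same holds for $E^+$. By this uniformity, $E^\pm$ are closed subsets of $\Sigma_h\times\CC^r$. Being complementary, they are continuous subbundles.
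\end{proof}

\begin{lemma}\label{orbit}
If $a$ is non-resonant, then $\|\pi_\rho(z)\|\le\|\pi(z)\|$ for all $\rho\in\Sigma_h$ and $z\in\cA$.
\end{lemma}

\begin{proof}
The set of $\rho$ for which the inequality holds is closed, because $\pi_\rho(z)$ is strongly continuous in $\rho$. It contains $\Sigma'\cap\Sigma_h$, since $\cZ_\rho=\RR$ there. So it suffices to treat $\rho\in\Sigma_\reg$ with an injective orbit.

Let $z\in C_c(\RR;C(M))$, and let $\eta,\zeta\in C_c(\RR)$ be unit vectors. Choose $T$ such that all three are supported in $(-T,T)$. If $S$ is a small transversal through $\rho$, then $(s,t)\mapsto\phi_t(s)$ is an open embedding of $S\times(-3T,3T)$ in $M$. Hence $\cA$ contains the subalgebra
\[
C_0(S)\otimes\cK\big(L^2(-3T,3T)\big).
\]
On this subalgebra, the kernel of $\pi$ is $C_0(S')\otimes\cK$ for an open set $S'\subset S$.

We claim that $\rho\notin S'$. Otherwise, let $V$ be the image of $S''\times(-T,T)$, where $S''$ is a connected neighborhood of $\rho$ in $S'$. Then $fg(A)=0$ if $f\in C_c(V)$ and $\hat g\in C_c(-T,T)$. These functions $g$ have no common zero, so $fg(A)=0$ for all $g\in C_0(\RR)$. Since $[A,\Op(f)]$ has symbol $-iH_af\in C_0(V)$ for $f\in C_c^\infty(V)$, Lemma \ref{inter} shows that $g(A)$ commutes with $C_0(V)$ for all $g\in C(\Rb)$. This contradicts Lemma \ref{nogap}.

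Now take $\chi\in C_c(S)$ with $0\le\chi\le1$ and $\chi(\rho)=1$. Then
\[
\big(\chi\otimes|\eta\rangle\langle\zeta|\big)\,z\,\big(\chi\otimes|\eta\rangle\langle\eta|\big)
=\chi(s)^2\,(\pi_s(z)\eta,\zeta)\otimes|\eta\rangle\langle\eta| .
\]
Since $\rho\notin S'$, applying $\pi$ gives $|(\pi_\rho(z)\eta,\zeta)|\le\|\pi(z)\|$.
\end{proof}

\subsection{Proof of the criterion}
\begin{proposition}\label{fredholm}
If $b$ is admissible, then $P_b$ is Fredholm. If $P_b$ is Fredholm, then \emph{(I)} holds, and so does \emph{(II)} when $a$ is non-resonant.
\end{proposition}

\begin{proof}
An element of a unital $C^*$-algebra is invertible if it is invertible in every irreducible representation. An irreducible representation of $\pi(\cA)+\CC1$ is of one of two kinds. Either it is a point of $\cZ$ over $\Sigma\setminus\Sigma_h$, or it vanishes on the corresponding ideal and comes from the unitalization of $C(\Sigma_h)\rtimes\RR$. If $b$ is admissible, then $x(b)$ is invertible in the first kind by \eqref{char} and Proposition \ref{spectrum}. It is invertible in the second kind by Lemma \ref{dich}. So $P_b$ is Fredholm.

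If $P_b$ is Fredholm, then $\pi(x(b))$ has an inverse in $1+M_r(\pi(\cA))$. Evaluation on $\cZ$ gives (I). If $a$ is non-resonant, then by Lemma \ref{orbit} the representations $\pi_\rho$, $\rho\in\Sigma_h$, factor through $\pi(\cA)$. So the $\pi_\rho(x(b))$ have uniformly bounded inverses, and (II) follows from Lemma \ref{dich}.
\end{proof}

\section{Proof of the index formula}\label{sec:proof}

In this section $b$ is admissible.

\subsection{The choice of $\sigma$}\label{sec:choices}
Extend $\Gamma$ continuously to $M$.

\begin{lemma}\label{choices}
There is a neighborhood $W$ of $\Sigma_h$ such that $b+it\Gamma$ has no real eigenvalue on $W\cap(\Sigma\setminus\Sigma_h)$, for any $t\ge0$. The set $C$ of \eqref{C} is compact and disjoint from $W$.
\end{lemma}

\begin{proof}
Let $\rho\in\Sigma_h$ be a limit of points of $\Sigma\setminus\Sigma_h$. Then $da(\rho)=0$, so $\rho$ is fixed by the flow. By (II), $b(\rho)$ has no real eigenvalue, and $E^\pm_\rho$ is its spectral subspace for the half-plane $\pm\operatorname{Im}>0$. Hence $(b+it\Gamma)/(1+t)$ has no real eigenvalue at $\rho$, for all $t\in[0,\infty]$. The existence of $W$ follows by compactness, and $t=0$ shows that $C\cap W=\emptyset$.

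A limit point $\rho$ of $C\cap N_\pm$ therefore lies in $\Sigma_\pm$. By continuity, $\pm b(\rho)$ has an eigenvalue in $(-\infty,-e(\rho)]$. By (I) this forces $\rho\in N$, so $\rho\in C$.
\end{proof}

Multiply $\Gamma$ by a cutoff with values in $[0,1]$ that equals $1$ on $\Sigma_h$ and is supported in $W$. Then $b+it\Gamma$ is admissible for all $t\ge0$. Indeed, (I) follows from Lemma \ref{choices}. For (II), the new term multiplies the solutions in $E^\pm$ by factors that only improve their decay.

Fix $K>2c_0\|b\|_\infty$, with $c_0$ as in \eqref{green}, and put
\[
b'=b+iK\Gamma .
\]
The projections onto $E^\pm$ have norm at most $c_0$. So $\|(\lambda+iK\Gamma)^{-1}\|\le2c_0/K$ on $\Sigma_h$ for real $\lambda$. Hence $b'$ has no real eigenvalue on $\Sigma_h$.

Next choose open neighborhoods $O_\pm$ of $M_\pm$ such that
\begin{itemize}
\item[(i)] $b'$ has no real eigenvalue on $O_+\cap O_-$;
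\item[(ii)] $\pm b'$ has no eigenvalue in $(-\infty,0]$ on $O_\pm\cap\Sigma_0$.
\end{itemize}
Condition (i) can be met because $M_+\cap M_-=\Sigma_h$. For (ii), let $\rho\in M_\pm$ be a limit of points of $\Sigma_0$. Either $\rho\in\Sigma_h$, or $\rho\in\Sigma_\pm$ and $Q_\rho=0$. In the second case $\rho\notin N$ and $Z_\rho=\pm[0,\infty)$. In both cases $\pm b'(\rho)$ has no eigenvalue in $(-\infty,0]$. So (ii) can be met by compactness.

Finally choose $\chi_\pm\in C_c(O_\pm)$ with values in $[0,1]$ and equal to $1$ on $M_\pm$, and choose $L>\|b\|_\infty+\|b'\|_\infty$. Put
\[
k=L(\chi_+-\chi_-),\qquad\sigma=b'+k .
\]
By (i), (ii) and the invertibility of $b'$ on $\Sigma_0$,
\begin{equation}\label{ray}
\sigma\text{ is invertible on }M,\text{ and }\pm\sigma\text{ has no eigenvalue in }(-\infty,0]\text{ on }M_\pm .
\end{equation}

\subsection{The Toeplitz term}
The set $C$ misses the support of $\Gamma$, so $b'=b$ has a real eigenvalue at each of its points. By (i), $C\cap N_\pm$ misses the support of $\chi_\mp$. The classes of the $u_j$ do not depend on $\kappa$. We may therefore choose $\kappa$ such that $\Gamma=0$ and $k=\pm L$ on its support in $N_\pm$. Extend $\kappa$ to $M$, with values in $[0,1]$ and with $\kappa=0$ on $\Sigma\setminus N$.

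The symbols
\[
b_t=b'+t(1-\kappa)k,\qquad0\le t\le1,
\]
are admissible. Adding a real scalar only multiplies the solutions of \eqref{transport} by a phase, so (II) holds. On $O_+\cap O_-$ there are no real eigenvalues. On the rest of $\Sigma_0$, (I) follows from (ii) and the invertibility of $b'$. On $C$ we have $b_t=b'$. At the remaining points of $\Sigma_\pm$, the matrix $\pm b'$ has no eigenvalue in $(-\infty,-e]$, and we add a non-negative scalar to it.

Hence $\ind P_b=\ind P_{b'}=\ind P_{b_1}$. By \eqref{ray}, $\sigma$ is admissible too. Since $b_1-\sigma=-\kappa k$, the element
\[
y=\pi(x(b_1))\,\pi(x(\sigma))^{-1}
\]
lies in $1+M_r(C_0(\cZ_N))$, and it equals $1$ outside the support of $\kappa$. By \eqref{char}, over $N_\pm$ it is
\[
y(\rho,\lambda)=\big(\lambda+b\pm(1-\kappa)L\big)\big(\lambda+b\pm L\big)^{-1}.
\]
So $y(\cdot,\pm h_j)=u_j$, and Proposition \ref{toeplitz} gives
\begin{equation}\label{half}
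\ind P_b=\ind P_\sigma+\sum_{j\ge0}\int_N\Ch(u_j)\wedge\Td(N).
\end{equation}

\subsection{The Atiyah--Singer term}
\begin{lemma}\label{classical}
$\ind P_\sigma=\ind\Op(\sigma)$.
\end{lemma}

\begin{proof}
We first show that $\sigma/\varepsilon$ is admissible for $0<\varepsilon\le1$. Condition (I) follows from \eqref{ray}. For (II) we may drop the real scalar $k$. The operator $D_t+b+i\varepsilon^{-1}K\Gamma$ has a Green's function bounded by $c_0e^{-K|t-t'|/\varepsilon}$, so its inverse has norm at most $2c_0\varepsilon/K$. It differs from $D_t+\varepsilon^{-1}b'$ by an operator of norm at most $\|b\|_\infty/\varepsilon$. Since $K>2c_0\|b\|_\infty$, a Neumann series and Lemma \ref{dich} give (II). Therefore
\[
\ind P_\sigma=\ind\big(\varepsilon A+\Op(\sigma)\big)\qquad(0<\varepsilon\le1).
\]

We let $\varepsilon\to0$ by means of an asymptotic morphism \cite{CH90}. Let $\cQ_\infty$ be the algebra of bounded families $(z_\varepsilon)$ in $\cQ$, modulo those that tend to $0$ with $\varepsilon$. By Lemma \ref{inter}, the commutator of $\arctan(\varepsilon A)$ with an operator of order zero is $O(\varepsilon)$. So $f\otimes g\mapsto(fg(\varepsilon A))$ defines a $*$-homomorphism
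\[
\Theta\colon C(M\times\Rb)\to\cQ_\infty .
\]
Let $Y\subset M\times\Rb$ be the closed set
\[
Y=(\Sigma\times\{0\})\cup\bigcup_\pm\Big(\big(M_\pm\times\{\pm\infty\}\big)\cup\big((\Sigma\cap M_\pm)\times\pm[0,\infty]\big)\Big).
\]
By Lemmas \ref{local}(c) and \ref{melin}, each point outside $Y$ has a product neighborhood such that $fg(\varepsilon A)=0$ for all $\varepsilon$ and all $f\otimes g$ supported in it. Hence $\Theta$ factors through $C(Y)$.

For $0\le t\le1$ consider
\[
\Phi_t(\rho,\lambda)=(1-t)\,\frac{\lambda+\sigma(\rho)}{(1+\lambda^2)^{1/2}}+t\,\sigma(\rho).
\]
This is a non-trivial combination of $\sigma(\rho)$ and $\sgn\lambda$ with non-negative coefficients. If $(\rho,\lambda)\in Y$ and $\pm\lambda>0$, then $\rho\in M_\pm$. So $\Phi_t$ is invertible on $Y$ by \eqref{ray}. The element $\Theta(\Phi_t)$ is represented by
\[
(1-t)\big(\varepsilon A+\Op(\sigma)\big)(1+\varepsilon^2A^2)^{-1/2}+t\Op(\sigma).
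\]
These operators are Lipschitz in $t$, uniformly in $\varepsilon$, and the inverses of the $\Theta(\Phi_t)$ are uniformly bounded. So for small $\varepsilon$ they are Fredholm for all $t$. Comparing $t=0$ with $t=1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The Fredholm criterion is Proposition \ref{fredholm}. The index formula follows from \eqref{half}, Lemma \ref{classical} and \eqref{AS}.
\end{proof}

\begin{remark}
If $\Sigma_h=\emptyset$, then the criterion and the index do not depend on $s$. As $s$ grows, the dimension of the kernel cannot increase and that of the cokernel cannot decrease. So both are constant, and the kernels of $P$ and $P^*$ consist of smooth functions.
\end{remark}

\section{Examples}\label{sec:ex}

\begin{example}[Arbitrary hyperplane fields]
Let $\theta$ be any $1$-form of unit length on $X$, and let $H=\ker\theta$. Let $T$ be a vector field with $\theta(T)=1$. Let $\Delta_H$ be a real selfadjoint differential operator with principal symbol $|\xi|_H|^2$, and consider
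\[
P=\Delta_H-i\gamma T,\qquad\gamma\colon X\to M_r(\CC).
\]
Then $\Sigma$ consists of the two sections $\pm\theta$, on which $b=\pm\gamma$. The non-zero eigenvalues of $d\theta|_H$ are $\pm i\mu_l$. The manifold $N$ consists of two copies of the open set $\Omega$ on which $\theta$ is a contact form.

So $P$ is Fredholm if and only if two conditions hold. On $\Omega$, no eigenvalue of $\gamma$ equals $\pm\sum(2k_l+1)\mu_l$. Off $\Omega$, no real eigenvalue of $\gamma$ has modulus at least $\sum\mu_l$. No bracket condition is needed.

Let $\dim X=3$ and $r=1$. Orient $\Omega$ by $\theta\wedge d\theta$, and $H|_\Omega$ by $d\theta$. For odd $k$ put
\[
w_k=\frac1{2\pi i}\,d\log\frac{\gamma+k\mu+\sgn(k)(1-\kappa)L}{\gamma+k\mu+\sgn(k)L}.
\]
On the section $\pm\theta$ we have $c_1(\nu^*)=\pm c_1(H)$ and $\Td(N)=1\pm\frac12c_1(H)$. Theorem \ref{thm1} gives
\[
\ind P=-\sum_{k\ \mathrm{odd}}\frac k2\int_\Omega w_k\wedge c_1(H).
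\]
For $\Omega=X$ this is the formula for contact manifolds \cite{vE10,BvE14}. For a foliation, $\Omega$ is empty and the index vanishes.
\end{example}

\begin{example}[Arbitrary zero sets]
Let $g\ge0$ be any smooth function on the torus $\RR^2/\mathbb Z^2$ with a nowhere dense zero set, and let
\[
P=D_x^2+D_y\,g\,D_y+\gamma D_y,
\]
with $\gamma$ a complex function. On $\{g=0\}$ put $\mu=(g_{xx}/2)^{1/2}$. Let $\mathcal C$ be the set of points near which $\{g=0\}$ is a smooth curve with $\mu>0$. We orient $\mathcal C$ by $dy$.

Then $P$ is Fredholm if and only if $\gamma$ is not an odd multiple of $\mu$ on $\mathcal C$, and is not a real number of modulus at least $\mu$ at the other zeros of $g$. With $w_k$ as above,
\[
\ind P=-\sum_{k\ \mathrm{odd}}\sgn(k)\int_{\mathcal C}w_k .
\]
Every integer occurs as soon as $\mathcal C$ contains an open arc, whatever the rest of the zero set is. It suffices to take $\gamma=i$ away from a short subarc, and to let $\gamma$ make small loops around $-\mu$ along that subarc.
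\end{example}

\end{document}
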